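\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{DEF}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\title{Smooth linearization of local actions of lattices of $SL(n,\R)$ on $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be $SL(n,\Z)$, or any other lattice of $SL(n,\R)$, $n\geq3$.
We show that every $C^\infty$-action of $\Gamma$ on an $n$-manifold is $C^\infty$-linearizable around each global fixed point.
Cairns and Ghys proved the corresponding statement for real-analytic actions.
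\end{abstract}

\section{Introduction}
Let $\G(\R^m,\Or)$ be the group of germs at the origin $\Or$ of $C^\infty$-diffeomorphisms of $\R^m$ fixing $\Or$.
A \textit{local action} of a group $\Gamma$ on $\R^m$ is a homomorphism $\rho:\Gamma\to\G(\R^m,\Or)$.
Its \textit{linear part} is the representation $\gamma\mapsto(d\rho(\gamma))_\Or$.
We call $\rho$ \textit{linearizable} if some element of $\G(\R^m,\Or)$ conjugates it to its linear part.

The classical examples are actions of compact groups (Bochner) and non-resonant contractions (Sternberg \cite{St}).
Analytic actions of semisimple Lie algebras are linearizable, while smooth ones need not be \cite{GS}.

Cairns and Ghys \cite{CG} studied the problem for $SL(n,\R)$ and its lattices.
They showed that smooth actions of the connected group $SL(n,\R)$ on $(\R^n,\Or)$ are linearizable, and that \textit{analytic} local actions of $SL(n,\Z)$, $n\geq3$, and of other lattices of higher rank are linearizable in every dimension.
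They also found non-linearizable actions of $SL(2,\Z)$ on $\R^2$ and, in the smooth category, of $SL(3,\Z)$ on $\R^8$.
This leaves the smooth local actions of $SL(n,\Z)$ on $\R^n$, a case which, as far as we know, has remained open.

Dimension $n$ has a special place in the Zimmer program.
The actions of lattices of $SL(n,\R)$ on closed $(n-1)$-manifolds were classified by Brown, Rodriguez Hertz and Wang \cite{BRW}.
In dimension $n$ there are the blow-ups of tori constructed by Katok and Lewis \cite{KL}, and a classification was conjectured by Fisher and Melnick \cite{FM}; see \cite{RW} for recent work on analytic actions.
Our main theorem determines the smooth actions in this dimension around their fixed points.

\begin{thm}\label{Main}
Let $\Gamma$ be a lattice of $SL(n,\R)$, $n\geq3$.
Every local action of $\Gamma$ on $\R^n$ is linearizable.
\end{thm}

As an application, a single finite orbit of a volume-preserving action produces a piece of a torus, as in the examples of Katok and Lewis.

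\begin{cor}\label{Torus}
Let a subgroup of finite index of $SL(n,\Z)$, $n\geq3$, act smoothly and with infinite image on a connected $n$-manifold $M$, preserving a smooth volume of finite total mass.
Let $o\in M$ have a finite orbit.
Then a subgroup of finite index preserves an open neighborhood of $o$, and its action there is smoothly conjugate to the action on $(\mathbb{T}^n\setminus F)/E$ induced by automorphisms of $\mathbb{T}^n$.
Here $F$ is finite, and $E$ is trivial or is generated by an involution $x\mapsto c-x$ with no fixed point outside $F$.
\end{cor}

Our strategy comes from the proofs of local rigidity of solvable group actions on spheres by Asaoka \cite{As} and Okada \cite{Ok}.
There the problem is first solved for Taylor expansions.
One contraction in the group then turns the formal conjugacy into a smooth map.
Finally, the relations of the group bound the failure of equivariance at a point by the same failure at points nearer to $\Or$, and a flat function satisfying such a bound is zero \cite[Section 6]{Ok}.

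The difficulty in our case is that $\Gamma$ contains no contraction, since its elements have determinant one.
We therefore let the contracting element depend on the direction, and average the resulting maps.
To compare the different choices we need a connectivity property of $\Gamma$.
For $SL(n,\Z)$ there is a second difficulty: a vector such as $(1,0,\dots,0)$ cannot be shortened at all, and the words which shorten nearby vectors have unbounded length.
We control these words by normalizing a group of commuting transvections to infinite order along the whole line.
This step needs $n\geq3$.

Section \ref{Lat} treats the linear action of $\Gamma$, and Section \ref{Line} the normalization along a line.
In Section \ref{Red} we reduce Theorem \ref{Main} to the case of flat perturbations, which is settled in Section \ref{Flat}.
Corollary \ref{Torus} is proved in Section \ref{Vol}.

Throughout, $n\geq3$ and $\G=\G(\R^n,\Or)$.
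A map is \textit{flat} along a set if all its derivatives, including that of order zero, vanish there.
``Flat'' alone means flat at $\Or$.
The letter $C$ denotes constants which may change from line to line.

\section{The linear actions of lattices}\label{Lat}
\begin{DEF}
A lattice of $SL(n,\R)$ is \textup{split} if it has finite index in $SL(n,\Z)$.
It is \textup{non-split} if it is cocompact, or has finite index in $\mathbf{G}(\Z)$ for a $\Q$-form $\mathbf{G}$ of $SL(n,\R)$ which does not split over $\Q$.
\end{DEF}

By the arithmeticity theorem \cite[Chapter IX]{Ma}, every lattice has a subgroup of finite index which is conjugate in $GL(n,\R)$ to a lattice of one of these two kinds.

\begin{prop}\label{Conn}
Let $\Gamma$ be split or non-split.
\begin{enumerate}
\item There are a finite symmetric set $S\subset\Gamma$ and $C_0\geq1$ such that, for every $z\neq\Or$ and $\delta\in\Gamma$, one can write $\delta=s_k\cdots s_1$ with $s_j\in S$ and
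\[
|s_j\cdots s_1z|\leq C_0\max(|z|,|\delta z|)\quad(1\leq j\leq k).
\]
\item Let $\kappa>0$, and let $\Sigma$ be the set of lines $\R z$ such that $|\gamma z|\geq\kappa|z|$ for all $\gamma\in\Gamma$.
If $\Gamma$ is split, $\Sigma$ is a finite set of rational lines.
If $\Gamma$ is non-split, $\Sigma$ is empty.
\end{enumerate}
\end{prop}

Item (i) is a form of controlled connectivity in the sense of Bieri and Geoghegan \cite{BG}, and (ii) is close to the description of horospherical limit points by Avramidi and Morris \cite{AM}.
We prove both in the form needed here.

\subsection{Split lattices}
\begin{lem}\label{Order}
If the numbers $w_0,w_1,\dots,w_k$ and their sum lie in $[-1,1]$, then $w_1,\dots,w_k$ can be reordered so that all the sums $w_0+\dots+w_j$ lie in $[-1,1]$.
\end{lem}
\begin{proof}
While terms of both signs remain, add one whose sign is opposite to that of the current sum.
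Afterwards the sums are monotone.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Conn} for split lattices]
We first prove (i) for $GL(n,\Z)$, with the maximum norm and $C_0=1$.
Assume $\max(|z|,|\delta z|)=1$.
The rows of a matrix in $GL(n,\Z)$ form a basis $(e_1,\dots,e_n)$ of the integral linear forms.
Call it \textit{good} if $|e_i(z)|\leq1$ for all $i$.
We have to pass from the standard basis to the rows $(m_1,\dots,m_n)$ of $\delta$ through good bases, by permutations, changes of sign, and moves $e_i\mapsto e_i\pm e_j$.

Suppose we have reached a good basis with $e_l=m_l$ for $l<k$.
Write $m_k=\sum a_ie_i$.
The integers $a_k,\dots,a_n$ have no common factor, and we may assume that they are non-negative.
If $i,j\geq k$ are distinct and $0<a_i\leq a_j$, the move $e_i\mapsto e_i+e_j$ lowers $a_k+\dots+a_n$.
We check that one such move keeps the basis good.
If $e_l(z)\neq0$ for some $l<k$, we first add $\pm e_l$ repeatedly to $e_i$ until $e_i(z)e_j(z)\leq0$.
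This passes through good bases and does not change $a_k,\dots,a_n$.
Otherwise $m_k(z)=\sum_{i\geq k}a_ie_i(z)$.
Then either some pair with positive coefficients has $e_i(z)e_j(z)\leq0$, or all these values have one sign, in which case $|e_i(z)+e_j(z)|\leq|m_k(z)|\leq1$.

We thus arrive at $m_k=e_k+\sum_{l<k}a_le_l$.
By Lemma \ref{Order}, we can now change $e_k$ into $m_k$ through good bases.
Induction on $k$ gives a path $1=g_0,g_1,\dots,\delta$ in $GL(n,\Z)$.
For $\delta\in\Gamma$, write $g_j=c_j\gamma_j$, where $\gamma_j\in\Gamma$ and $c_j$ lies in a fixed set of coset representatives containing $1$.
The elements $\gamma_{j+1}\gamma_j^{-1}$ lie in a fixed finite set, and $|\gamma_jz|\leq C|g_jz|$.
This proves (i).

If $z$ lies on no rational line, the Euclidean algorithm gives $\inf|gz|=0$ over $GL(n,\Z)$, and hence over $\Gamma$.
If $p\in\Z^n$ is primitive, then $gp=(1,0,\dots,0)$ for some $g\in GL(n,\Z)$.
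So
\begin{equation}\label{prim}
\min_{\gamma\in\Gamma}|\gamma p|\leq C
\end{equation}
with $C$ independent of $p$, and (ii) follows.
\end{proof}

\subsection{Non-split lattices}
Let $X=SL(n,\R)/SO(n)$, with base point $x_0$.
For $z\neq\Or$, put $b_z(gx_0)=\log|g^{-1}z|$.
This is a fixed multiple of a Busemann function, so it is convex and uniformly Lipschitz.
The vector $-\nabla b_z$ points to a point at infinity whose stabilizer is that of the line $\R z$.

Suppose that $\Gamma\subset\mathbf{G}(\Z)$ is not cocompact.
We recall reduction theory \cite{Bo}, \cite[III.2]{BJ}, stated with Busemann functions in the manner of \cite{BKW}.
Each maximal $\Q$-parabolic subgroup $Q$ has a Busemann function $\beta_Q$ which increases in the direction of the split center of $Q$, and these can be normalized to depend $\Gamma$-equivariantly on $Q$.
Let $P$ be a minimal $\Q$-parabolic subgroup.
Write $\beta_1^P,\dots,\beta_l^P$ for the functions of the maximal ones containing $P$, numbered by type.
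At every point their gradients are linearly independent, and every non-zero vector in the convex cone they span points to a point at infinity with $\Q$-parabolic stabilizer.
The simple roots define functions $\alpha_i^P=\sum_jc_{ij}\beta_j^P$, where the matrix $(c_{ij})$ is independent of $P$, has non-positive entries off the diagonal, and has a non-negative inverse.
There are constants $r_0,r_1$ for which the following hold, where $P$ is said to \textit{reduce} $x$ if $\alpha_i^P(x)>r_0$ for all $i$.
\begin{itemize}
\item Every $x\in X$ is reduced by some $P$.
\item If $P$ and $P'$ reduce $x$ and $\alpha_i^P(x)\geq r_1$, then $\beta_i^P=\beta_i^{P'}$.
\item For each $T$, the points $x$ reduced by some $P$ with $\max_i\beta_i^P(x)\leq T$ form a relatively compact set modulo $\Gamma$.
\end{itemize}

\begin{lem}\label{Push}
Let $\Gamma$ be non-split.
There is a $\Gamma$-invariant set $X_0\subset X$ with compact quotient which has the following property.
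For every $z\neq\Or$ there is a flow on $X$ which fixes $\Gamma x_0$ pointwise, does not increase $b_z$, and carries each compact set into $X_0$ in finite time.
\end{lem}
\begin{proof}
If $\Gamma$ is cocompact, take $X_0=X$.
Otherwise define $e_j>0$ by $\sum_jc_{ij}e_j=1$ for all $i$, and put $f_P=\max_j\beta_j^P/e_j$.
If the maximum at $x$ is attained at $i$, then $\alpha_i^P(x)\geq f_P(x)$, since $c_{ij}\leq0$ for $j\neq i$.
Consequently $f(x)=\max(r_1,f_P(x))$ is the same for all $P$ reducing $x$.
The function $f$ is continuous, $\Gamma$-invariant, and proper modulo $\Gamma$.
Increasing $r_1$, we may assume $f(x_0)=r_1$.

The stabilizer of a line is never a $\Q$-parabolic subgroup.
Otherwise an end vertex of the diagram $A_{n-1}$ would be a distinguished Galois orbit, and $\mathbf{G}$ would split \cite{Ti}.
So $-\nabla b_z$ is never in the cone spanned by the $\nabla\beta_i^P$.
By separation of convex sets, for all $x,P,z$ there is a unit vector $v\in T_xX$ with
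\[
db_z(v)<-\epsilon,\qquad d\beta_i^P(v)<-\epsilon e_i\quad(1\leq i\leq l)
\]
for some $\epsilon>0$.
One $\epsilon$ works for all $x,P,z$, because all pairs $(x,P)$ are equivalent under $SL(n,\R)$ and the space of lines is compact.

Near a point of $\{f>r_1\}$ we have $f=f_P$ for a fixed $P$, so the directional derivative $f'(x;v)$ is convex in $v$.
Hence a partition of unity gives a smooth vector field $v$ on $\{f>r_1\}$ with $|v|\leq1$, $db_z(v)\leq0$ and $f'(x;v)\leq-\epsilon$.
Multiply it by a cut-off function which vanishes near $\{f=r_1\}$ and equals $1$ on $\{f\geq r_1+1\}$.
Its flow has the required properties for $X_0=\{f\leq r_1+1\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Conn} for non-split lattices]
Note that $b_z(\gamma^{-1}x_0)=\log|\gamma z|$, and that $X_0$ is within bounded distance of $\Gamma x_0$.
Applying the flow to points where $b_z$ is very negative proves (ii).
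For (i), apply it to the geodesic from $x_0$ to $\delta^{-1}x_0$.
We obtain a path in $X_0$ with the same endpoints, on which $b_z\leq\log\max(|z|,|\delta z|)$.
Follow it at bounded distance by points $\gamma_j^{-1}x_0$ with bounded steps, where $\gamma_0=1$ and $\gamma_k=\delta$, and put $s_j=\gamma_j\gamma_{j-1}^{-1}$.
\end{proof}

\section{Normalization along a line}\label{Line}
In this section $d=n-1\geq2$, and points are written $x=(t,y)\in\R\times\R^d$.
The line $\{y=0\}$ is called the \textit{axis}.
Let $V\cong\Z^d$ be the group generated by the transvections $a_i(t,y)=(t+y_i,y)$.
We fix commuting germs $f_1,\dots,f_d\in\G$ such that each $f_i-a_i$ is flat.

\subsection{Commuting transvections}
\begin{prop}\label{Axis}
There is $\psi\in\G$ such that $\psi-\id$ is flat and each $\psi^{-1}f_i\psi-a_i$ is flat along the axis.
\end{prop}
\begin{proof}
Put $\Delta_i\varphi=\varphi\circ f_i-\varphi$.
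These operators commute.
If $\tau$ is a function with $\tau-t$ flat, then $(\tau,\Delta_1\tau,\dots,\Delta_d\tau)$ is a system of coordinates which differs from the original one by a flat map.
Denoting it again by $(t,y)$, we have
\[
f_i(t,y)=(t+y_i,\ y+b_i(t,y)),
\]
where the components $b_{ik}=\Delta_i\Delta_k\tau$ of $b_i$ are flat and symmetric in $i,k$.
We look for $\tau$ such that $b$ is flat along the axis, starting from $\tau=t$.

Commutativity means that $b_i\circ f_j-b_i$ is symmetric in $i,j$.
We write
\begin{equation}\label{comm}
b_i\circ f_j-b_i=\bigl(b_i(t+y_j,y)-b_i(t,y)\bigr)+A_{ij}b_j,
\end{equation}
where $A_{ij}(t,y)=\int_0^1(D_yb_i)(t+y_j,y+sb_j(t,y))\,ds$ is flat.
Let $b^{(m)}(t)$ be the part of degree $m$ of the Taylor expansion of $b$ in $y$ at $(t,0)$.
A dot will denote the derivative in $t$.

For a symmetric array $B=(B_{ik})$ of homogeneous polynomials of degree $m$ in $y$, put $(\partial B)_{ijk}=y_jB_{ik}-y_iB_{jk}$.
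If $\partial B=0$, then $B_{ik}=y_iw_k$ because $d\geq2$, and the symmetry gives
\begin{equation}\label{ker}
B_{ik}=y_iy_kw
\end{equation}
for a polynomial $w$ of degree $m-2$.
In particular $\partial$ is injective for $m=0,1$.

\textit{Degrees $0$ and $1$.}
Put $\sigma(t)=|b^{(0)}(t)|+|b^{(1)}(t)|$.
Then $|A_{ij}(t,0)|\leq C\sigma(t)$.
Hence the part of degree $2$ of $A_{ij}b_j$ is $O(\sigma)$.
Its part of degree $1$ is $O(|t|\sigma)$, as $A_{ij}$ is flat.
Antisymmetrizing (\ref{comm}) in degrees $1$ and $2$, we get
\[
\partial\dot b^{(0)}=O(|t|\sigma),\qquad\partial\dot b^{(1)}+\Phi\ddot b^{(0)}=O(\sigma),
\]
where $\Phi$ is a constant linear map.
The first relation gives $|\dot b^{(0)}|\leq C|t|\sigma$.
Integrating both relations from $0$, we obtain
\[
\sigma(t)\leq C|t|\sigma(t)+C\Bigl|\int_0^t\sigma\Bigr|.
\]
By Gronwall's inequality, $\sigma=0$ on an interval around $0$.
So $b\in I^2$, where $I$ is the ideal of the functions vanishing on this segment of the axis.

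\textit{Degree $2$.}
The part of degree $3$ of (\ref{comm}) now gives $\partial\dot b^{(2)}+q(b^{(2)})=0$, where $q(B)_{ij}=(D_yB_i)B_j-(D_yB_j)B_i$.
If $B$ has the form (\ref{ker}), then $(D_yB_i)B_j=2w^2y_iy_jy$, so $q(B)=0$.
Thus $|q(B)|\leq C|\partial B|$ for bounded $B$, and Gronwall's inequality shows $\partial b^{(2)}=0$.
Therefore $b_{ij}\equiv w(t)y_iy_j$ modulo $I^3$, with $w$ flat.
For a function $\varphi(t)$,
\[
\Delta_i\Delta_j\varphi\equiv(\ddot\varphi+w\dot\varphi)y_iy_j\mod I^3.
\]
Take $\tau=\varphi(t)$, where $\varphi(0)=0$ and $\dot\varphi=\exp(-\int_0^tw)$.
The new coordinates have the same axis, and in them $b\in I^3$.

\textit{Higher degrees.}
Keep these coordinates.
For $\varphi\in I^k$ we have $\Delta_i\varphi\equiv y_i\dot\varphi$ modulo $I^{k+2}$.
Suppose that $\tau-t\in I$ is flat and that all $\Delta_i\Delta_k\tau$ lie in $I^m$, $m\geq3$.
Let $B(t)$ be their part of degree $m$.
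Since $\Delta_j\Delta_i\Delta_k\tau$ is symmetric, $\partial\dot B=0$.
As $B(0)=0$, the array $B(t)$ has the form (\ref{ker}), where the coefficients of $w$ are flat functions of $t$.
Let $\varphi\in I^{m-2}$ be the solution of $\ddot\varphi=-w$ with $\varphi=\dot\varphi=0$ at $t=0$.
Then $\Delta_i\Delta_k(\tau+\varphi)\in I^{m+1}$.

All these corrections are defined over the same interval.
By Borel's lemma with a parameter, their formal sum is the Taylor expansion along the axis of a smooth function $\tau-t$.
This function is flat at $\Or$, we have $\Delta_i\tau\equiv y_i$ modulo $I^2$, and $\Delta_i\Delta_k\tau$ is flat along the axis.
The inverse of the total change of coordinates is the required $\psi$.
\end{proof}

\subsection{Long words}
Put $g_i=\psi^{-1}f_i\psi$, and fix representatives of the germs $\psi^{\pm1}$ and $g_i^{\pm1}$.

\begin{lem}\label{Long}
There is $c>0$ with the following property.
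Let $|x|<c$, $y\neq0$, and let $v\in V$ be given by a word of length $k<c/|y|$ in the $a_i^{\pm1}$.
Then the corresponding composite $g_v$ of the $g_i^{\pm1}$ is defined near $x$ and is independent of the choice of such a word.
The intermediate images of $x$ have norm at most $C(|x|+k|y|)$, and for all $r,N\geq0$,
\[
\|D^r(g_v-v)(x)\|\leq C_{r,N}|y|^N.
\]
\end{lem}
\begin{proof}
One letter changes $y$ by $O(|y|^3)$ and $t$ by $O(|y|)$.
So, for small $c$, the distance to the axis stays within a factor $2$ of its initial value $\eta$, and the orbit stays in a neighborhood of $\Or$ where the relations of $V$ hold.
Two words for $v$ can be brought to the same word by exchanges and cancellations of adjacent letters, which do not increase the length.
Thus $g_v$ is well defined.

Conjugate by the linear map $(t,y)\mapsto(\eta t,y)$.
The $j$-th letter becomes $L_j+e_j$, where $L_j$ is linear, $\|L_j\|\leq1+\eta$, and every derivative of $e_j$ along the orbit is $O(\eta^N)$ for all $N$.
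Let $G_j$ be the composite of the first $j$ letters, and $E_j=G_j-L_j\cdots L_1$.
Then $E_{j+1}=L_{j+1}E_j+e_{j+1}\circ G_j$.
By the chain rule and induction on $r$, at the given point we have
\[
\|D^rE_{j+1}\|\leq(1+C\eta)\|D^rE_j\|+C_{r,N}\eta^N,
\]
and so $\|D^rE_j\|\leq C_{r,N}\eta^{N-1}$ for $j<c/\eta$.
Undoing the conjugation costs a fixed power of $\eta$.
\end{proof}

We write $f_v=\psi g_v\psi^{-1}$; this is the composite of the $f_i^{\pm1}$ along the word.

\begin{DEF}
For $x=(t,y)$ outside the axis, put $\theta=\theta(x)=|y|/|x|$.
An element $v\in V$ is \textup{$K$-admissible} for $x$ if it has length at most $K/\theta$ and $|vx|\leq K|y|$.
\end{DEF}

Let $B_z$ denote the closed ball of radius $|z|^2$ centered at $z$.

\begin{lem}\label{Adm}
Fix $K$.
If $x$ is sufficiently small and $v$ is $K$-admissible for $x$, the following hold, with constants independent of $x$ and $v$.
\begin{enumerate}
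\item The map $f_{v^{-1}}$ is defined on $B_{vx}$ by any word of length at most $K/\theta$, with intermediate points of norm $O(|x|)$.
On this ball $\|D^rf_{v^{-1}}\|\leq C_r\theta^{-r}$ for $r\geq1$.
\item $\|D^r(f_{v^{-1}}\circ v-\psi)(x)\|\leq C_{r,N}|y|^N$ for all $r,N$.
\end{enumerate}
\end{lem}
\begin{proof}
On $B_{vx}$ every derivative of $\psi^{-1}-\id$ is $O(|y|^N)$ for all $N$, because $|vx|\leq K|y|$.
In particular, the points of $\psi^{-1}(B_{vx})$ are at distance between $|y|/2$ and $2|y|$ from the axis.
Since $K/\theta=K|x|/|y|$, Lemma \ref{Long} applies to them when $x$ is small.
Both items follow from the chain rule and $\|v^{\pm1}\|\leq C\theta^{-1}\leq C|y|^{-1}$.
\end{proof}

\section{Linearization of the local actions}\label{Red}
In this section we derive Theorem \ref{Main} from the following proposition, whose proof occupies Section \ref{Flat}.

\begin{prop}\label{Main1}
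Let $\Gamma$ be split or non-split, and let $\rho:\Gamma\to\G$ be a homomorphism such that $\rho(\gamma)-\gamma$ is flat for every $\gamma$.
Then there is $h\in\G$ such that $h-\id$ is flat and $\rho(\gamma)h=h\gamma$ for every $\gamma$.
\end{prop}

The reduction follows \cite{CG} and uses three known facts about a lattice $\Gamma$ of $SL(n,\R)$.
\begin{itemize}
\item A homomorphism $\Gamma\to GL(n,\R)$ with infinite image is, on a subgroup of finite index, conjugate to $\gamma\mapsto\gamma$ or to $\gamma\mapsto(\gamma^T)^{-1}$.
This is a case of superrigidity \cite[Chapters VII, IX]{Ma}.
(The closure of an infinite bounded image would have dimension at least $n^2-1>\dim O(n)$.)
\item $\Gamma$ is finitely generated, and $H^1(\Gamma,W)=0$ for every finite-dimensional real representation $W$ \cite[Chapter IX]{Ma}.
\item A local action of $\Gamma$ with trivial linear part is trivial.
This is Thurston's stability theorem \cite{Th}, which applies since $H^1(\Gamma,\R)=0$.
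\end{itemize}

\begin{proof}[Proof of Theorem \ref{Main} from Proposition \ref{Main1}]
Let $L$ be the linear part of $\rho$.
Suppose that $k\in\G$ satisfies $(dk)_\Or=\id$ and $k\rho(\gamma)=L(\gamma)k$ on a subgroup $\Gamma'$ of finite index.
Then the average of $L(\gamma)^{-1}k\rho(\gamma)$ over the cosets $\Gamma'\gamma$ satisfies the same conditions on $\Gamma$.
So we may pass to subgroups of finite index.

If $L$ has finite image, then $\rho$ is trivial on $\ker L$, and we are done.
Otherwise, after linear conjugations and possibly an inverse transposition of $\Gamma$, we may assume that $\Gamma$ is split or non-split and that $L(\gamma)=\gamma$.
If all $\rho(\gamma)\gamma^{-1}-\id$ are $O(|x|^m)$, $m\geq2$, their parts of degree $m$ form a cocycle with values in the homogeneous polynomial maps of degree $m$.
It is a coboundary, so it is removed by a conjugation of the form $\id+(\text{degree }m)$.
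Induction on $m$ and Borel's lemma give a conjugate of $\rho$ to which Proposition \ref{Main1} applies.
\end{proof}

\section{Linearization of the flat perturbations}\label{Flat}
The proof of Proposition \ref{Main1} has three steps.
We choose a family of elements of $\Gamma$ which replaces the contraction, construct $h$ from this family, and prove that $h$ is equivariant.

\subsection{A family of contractions}
Take $S$ and $C_0$ from Proposition \ref{Conn}, fix $\kappa>0$ with
\begin{equation}\label{kappa}
C_0\,\kappa\max_{s\in S}\|s\|\leq\tfrac14,
\end{equation}
and let $\Sigma$ be the corresponding finite set of lines.
For a fixed $\gamma$, we denote by $f_\gamma$ a representative of $\rho(\gamma)$.

Suppose that $\Gamma$ is split and that $\ell$ is a rational line.
The elements of $\Gamma$ acting trivially on $\ell$ and on $\R^n/\ell$ form a group $V_\ell$.
In suitable linear coordinates $(t,y)$, it is the group $V$ of Section \ref{Line}, and $\ell$ is the axis.
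We apply that section to $\rho|_{V_\ell}$, and denote the map $\psi$ by $\psi_\ell$.
Constants may depend on $\ell$.

Choose a smooth partition of unity $\varphi_1,\dots,\varphi_d$ on $\mathbb{RP}^{d-1}$ with $|y|\leq C|y_i|$ on the support of $\varphi_i$.
Choose also a smooth function $\omega\geq0$, supported in $(-1,1)$, with $\sum_{k\in\Z}\omega(\,\cdot+k)=1$.
The functions
\begin{equation}\label{pou}
\varphi_i(y)\,\omega(t/y_i+k)\quad(1\leq i\leq d,\ k\in\Z)
\end{equation}
form a partition of unity on $\R^n\setminus\ell$.
On the support of (\ref{pou}), the element $a_i^k$ is $K$-admissible for a fixed $K$, and $|a_i^kx|$ is comparable to $|y|$.
In particular, $|a_i^kx|<\kappa|x|$ when $x$ lies in a sufficiently thin cone around $\ell$.

For $\ell\in\Sigma$, take such cones, disjoint away from $\Or$.
By the definition of $\Sigma$, there is a finite smooth partition of unity on $\mathbb{RP}^{n-1}$ of the following kind.
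It has one member $\chi_\ell$ supported in each cone, with $\chi_\ell=1$ near $\ell$.
For each other member there is $\gamma\in\Gamma$ with $|\gamma x|<\kappa|x|$ on its support.
Subdivide each $\chi_\ell$ by the functions (\ref{pou}).

We obtain a locally finite partition of unity $(\chi_\alpha)$, of bounded multiplicity, on the complement of $\Or$ and of the lines of $\Sigma$.
To each $\alpha$ is attached an element $\gamma_\alpha\in\Gamma$ with
\[
\theta_\alpha:=|\gamma_\alpha x|/|x|<\kappa\quad\text{on the support of }\chi_\alpha.
\]
Put $F_\alpha=f_{\gamma_\alpha^{-1}}$, defined by Lemma \ref{Adm} for the indices coming from (\ref{pou}).
There is $0<R<1$ such that, for all $\alpha$ and all $x$ in the support of $\chi_\alpha$ with $|x|\leq R$,
\begin{equation}\label{est}
\|\gamma_\alpha\|\leq C\theta_\alpha^{-1},\quad
\|D^r\chi_\alpha(x)\|\leq C_r|\gamma_\alpha x|^{-2r},\quad
\sup_{B_{\gamma_\alpha x}}\|D^rF_\alpha\|\leq C_r\theta_\alpha^{-r}.
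\end{equation}
For the indices coming from (\ref{pou}), this follows from Lemma \ref{Adm} and differentiation of $t/y_i$.
The other indices are finite in number.
For a non-split lattice they are the only ones.

\subsection{Construction of the conjugacy}
\begin{prop}\label{Fix}
There is $h\in\G$ such that $h-\id$ is flat and, for small $x\neq\Or$ outside the lines of $\Sigma$,
\begin{equation}\label{avg}
h(x)=\sum_\alpha\chi_\alpha(x)\,F_\alpha(h(\gamma_\alpha x)).
\end{equation}
\end{prop}
\begin{proof}
Denote the right-hand side by $Th(x)$.
Put $Th(\Or)=\Or$, and $Th=\psi_\ell$ on $\ell\in\Sigma$.

First, $T\id-\id$ is smooth and flat.
Indeed, by Lemma \ref{Adm} (ii), the indices belonging to $\ell$ contribute $\chi_\ell\cdot(\psi_\ell-\id)$ plus a map all of whose derivatives are $O(|y|^N)$ for all $N$.
Each remaining index contributes a flat map multiplied by a smooth homogeneous function.

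Let $\mathcal H$ be the set of smooth maps $h=\id+u$ on $\{|x|\leq R\}$ with $u$ flat and $|u(x)|\leq|x|^{N_0}$, where $N_0\geq2$ is to be chosen.
For $h,h'\in\mathcal H$, (\ref{est}) gives
\[
\sup\frac{|Th-Th'|}{|x|^{N_0}}\leq C\kappa^{N_0-1}\sup\frac{|h-h'|}{|x|^{N_0}}.
\]
Choose $N_0$ with $C\kappa^{N_0-1}\leq1/2$, and then decrease $R$ so that $|T\id-\id|\leq|x|^{N_0}/2$.
We have
\begin{equation}\label{rem}
(Th-T\id)(x)=\sum_\alpha\chi_\alpha(x)\bigl(F_\alpha(\gamma_\alpha x+u(\gamma_\alpha x))-F_\alpha(\gamma_\alpha x)\bigr).
\end{equation}
As $u$ is flat, (\ref{est}) shows that every derivative of the $\alpha$-th term is $O(|\gamma_\alpha x|^N)$ for all $N$, uniformly in $\alpha$.
So (\ref{rem}) extends smoothly by zero to $\Or$ and to the lines of $\Sigma$.
Thus $T$ preserves $\mathcal H$, and the maps $T^k\id=\id+u_k$ converge uniformly to a solution $h$ of (\ref{avg}).

It remains to show that
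\[
M_k(r,N)=\sup_{0<|x|\leq R}\|D^ru_k(x)\|/|x|^N
\]
is bounded in $k$ for all $r$ and $N$.
The Arzel\`a--Ascoli theorem then shows that $h-\id$ is smooth and flat.

We use induction on $r$.
For $r\geq1$, differentiate (\ref{rem}) $r$ times with $u=u_k$.
The terms containing $D^ru_k$ are at most $C_r\theta_\alpha^{-r-1}\|D^ru_k(\gamma_\alpha x)\|$.
By (\ref{est}), the mean value theorem and the boundedness of the lower derivatives, the others are at most a constant times a fixed negative power of $|\gamma_\alpha x|$ times $\max_{j<r}\|D^ju_k(\gamma_\alpha x)\|$.
By induction they are $O(|x|^N)$ for all $N$, uniformly in $k$.
Hence, for $N>r+1$,
\[
M_{k+1}(r,N)\leq C_r\kappa^{N-r-1}M_k(r,N)+C_{r,N}.
\]
For $r=0$ the same inequality follows from the mean value theorem.
Since $C_r$ is independent of $N$, the sequence is bounded for large $N$, and therefore for all $N$.
\end{proof}

\subsection{Equivariance of the conjugacy}
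For small $r>0$, put
\[
\mathcal E(r)=\max_{s\in S}\sup_{|z|\leq r}|f_s(h(z))-h(sz)|.
\]
Then $\mathcal E(r)=O(r^N)$ for all $N$, and we want to show that $\mathcal E$ vanishes near $0$.
For a fixed word $\gamma=s_k\cdots s_1$ in $S$ and small $z$, a telescoping sum gives
\begin{equation}\label{tel}
|f_\gamma(h(z))-h(\gamma z)|\leq C\,\mathcal E\bigl(\max_{0\leq j<k}|s_j\cdots s_1z|\bigr).
\end{equation}

\begin{lem}\label{Irr}
Let $\ell$ be a line, assumed irrational if $\Gamma$ is split, and let $s\in S$.
For all small $x$ in some cone around $\ell$,
\[
|f_s(h(x))-h(sx)|\leq C\,\mathcal E(|x|/2).
\]
\end{lem}
\begin{proof}
Neither $\ell$ nor $s\ell$ belongs to $\Sigma$.
So, for $x$ in a thin cone around $\ell$, equation (\ref{avg}) expresses $h(x)$ and $h(sx)$ as convex combinations of finitely many points
\[
P_\alpha=F_\alpha(h(\gamma_\alpha x)),\qquad P'_\beta=F_\beta(h(\gamma_\beta sx)),
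\]
respectively, where the support of $\chi_\alpha$ contains $\ell$ and that of $\chi_\beta$ contains $s\ell$.
Put $\delta=\gamma_\beta s\gamma_\alpha^{-1}$, and let $z$ be a unit vector in $\ell$.
By Proposition \ref{Conn} (i) and (\ref{kappa}), there is a word for $\delta$ along which the images of $\gamma_\alpha z$ have norm at most $1/4$.
In a thinner cone, the images of $\gamma_\alpha x$ have norm at most $|x|/2$.

Since $f_sF_\alpha=F_\beta f_\delta$ as germs, (\ref{tel}) gives $|f_s(P_\alpha)-P'_\beta|\leq C\mathcal E(|x|/2)$ for all $\alpha,\beta$.
Thus every $P_\alpha$, and hence $h(x)$, is within $C\mathcal E(|x|/2)$ of $f_s^{-1}(P'_\beta)$.
Apply $f_s$ and average over $\beta$.
\end{proof}

\begin{lem}\label{Rat}
Let $\Gamma$ be split, $\ell$ a rational line, and $s\in S$.
For all small $x\notin\ell$ in some cone around $\ell$,
\[
|f_s(h(x))-h(sx)|\leq C\theta^{-2}\,\mathcal E(C\theta|x|),
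\]
where $\theta=\theta(x)$ is defined with respect to $\ell$.
\end{lem}
\begin{proof}
We write $P\approx P'$ if $|P-P'|\leq C\theta^{-2}\mathcal E(C\theta|x|)$ whenever $|x|$ and $\theta$ are small enough.
``Admissible'' will mean $K$-admissible for some $K$ independent of $x$.
Such elements exist by (\ref{pou}).
For an admissible $v\in V_\ell$, put
\[
H_\ell(x,v)=f_{v^{-1}}(h(vx)).
\]
For a fixed $\gamma\in\Gamma$, the element $\gamma v\gamma^{-1}\in V_{\gamma\ell}$ is admissible for $\gamma x$, and the number $\theta(\gamma x)$ defined with respect to $\gamma\ell$ is comparable to $\theta$.
We claim that, for every rational line $\ell$ and admissible $v,v'$,
\begin{align}
H_\ell(x,v)&\approx H_\ell(x,v'),\label{c1}\\
f_\gamma(H_\ell(x,v))&\approx H_{\gamma\ell}(\gamma x,\gamma v\gamma^{-1}),\label{c2}\\
h(x)&\approx H_\ell(x,v).\label{c3}
\end{align}
The lemma follows from (\ref{c3}) for $\ell$ and $s\ell$, and (\ref{c2}) for $\gamma=s$.

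To prove (\ref{c1}), write $v'v^{-1}$ as a word of length $O(1/\theta)$.
Each letter changes $t$ by some $\pm y_i$.
By Lemma \ref{Order}, we can order the letters so that the resulting path $v=v_0,v_1,\dots,v_k=v'$ satisfies $|v_jx|\leq C\theta|x|$.
Then all $v_j$ are admissible with a common $K$.
If $v_{j+1}=av_j$, Lemma \ref{Adm} (i) shows that
\[
H_\ell(x,v_j)=f_{v_{j+1}^{-1}}\bigl(f_a(h(v_jx))\bigr),\qquad
H_\ell(x,v_{j+1})=f_{v_{j+1}^{-1}}\bigl(h(av_jx)\bigr).
\]
By flatness both arguments lie in $B_{v_{j+1}x}$, and by (\ref{tel}) they differ by at most $C\mathcal E(C\theta|x|)$.
On this ball the Lipschitz constant is $O(1/\theta)$.
Summing over the $O(1/\theta)$ steps proves (\ref{c1}).

For (\ref{c2}), move $f_\gamma$ through the word for $v^{-1}$ one letter at a time.
This uses only finitely many relations between germs, at points of norm $O(|x|)$.
We obtain
\[
f_\gamma(H_\ell(x,v))=f_{\gamma v^{-1}\gamma^{-1}}\bigl(f_\gamma(h(vx))\bigr).
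\]
By (\ref{tel}) and Lemma \ref{Adm} (i), replacing $f_\gamma(h(vx))$ with $h(\gamma vx)$ changes this by at most $C\theta^{-1}\mathcal E(C\theta|x|)$.

We prove (\ref{c3}) by induction on the norm of a primitive vector $p\in\ell\cap\Z^n$.
If $\ell\in\Sigma$, then (\ref{avg}) expresses $h(x)$ as a convex combination of points $H_\ell(x,v')$, and (\ref{c1}) applies.
If $\ell\notin\Sigma$, only finitely many indices $\alpha$ occur in (\ref{avg}) near $\ell$, and they satisfy $|\gamma_\alpha p|<\kappa|p|$.
By the induction hypothesis for $\gamma_\alpha\ell$ and by (\ref{c2}),
\[
F_\alpha(h(\gamma_\alpha x))\approx F_\alpha\bigl(H_{\gamma_\alpha\ell}(\gamma_\alpha x,\gamma_\alpha v\gamma_\alpha^{-1})\bigr)\approx H_\ell(x,v).
\]
Averaging over $\alpha$ gives (\ref{c3}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Main1}]
Shrink the cones of Lemma \ref{Rat} so that $C\theta\leq1/2$ in them.
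Finitely many of the cones of Lemmas \ref{Irr} and \ref{Rat} cover $\R^n\setminus\{\Or\}$.
Let $R_0>0$ be such that the corresponding inequalities hold for $|x|\leq R_0$ and all $s\in S$.
For $N\geq2$, the number $M_N=\sup_{0<r\leq R_0}\mathcal E(r)/r^N$ is finite.
The two lemmas give
\[
|f_s(h(x))-h(sx)|\leq C2^{-N}M_N|x|^N\quad(|x|\leq R_0),
\]
with $C$ independent of $N$.
This holds at first outside finitely many lines, and then everywhere by continuity.
Hence $M_N\leq C2^{-N}M_N$, and so $M_N=0$ for large $N$.
Thus $\rho(s)h=hs$ for all $s$ in the generating set $S$.
\end{proof}

\section{Volume-preserving actions with a finite orbit}\label{Vol}
We use two results on a subgroup $\Gamma$ of finite index in $SL(n,\Z)$.
First, if $x,x'\in\R^n$ are linearly independent and their span contains no non-zero rational vector, then the $SL(n,\Z)$-orbit of $(x,x')$ is dense in $\R^n\times\R^n$ \cite{DR}.
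So the closure of its $\Gamma$-orbit has interior points.
Second, if $\Gamma$ preserves a lattice $\Lambda\subset\R^n$, then every proper closed invariant subset of $\R^n/\Lambda$ is finite \cite{GSt,Mu}.

\begin{proof}[Proof of Corollary \ref{Torus}]
Let $\Gamma$ be the stabilizer of $o$.
Its linear part has infinite image.
Otherwise, by Thurston's theorem, the set where the kernel of the linear part acts with trivial $1$-jet would be open, closed and non-empty, and the action would be finite.
Pass to a subgroup of finite index, and apply the inverse transposition if necessary.
Then Theorem \ref{Main} gives a chart $h$ with $h(\Or)=o$ and $s\cdot h(x)=h(sx)$ for $s\in S$ and small $x$.

Let $B$ be a sufficiently small ball around $\Or$, and put $\Omega=\Gamma B$.
By Proposition \ref{Conn} (i), the formula $\bar h(\gamma x)=\gamma\cdot h(x)$, $x\in B$, defines an equivariant local diffeomorphism $\bar h:\Omega\to M$.
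The orbit of a vector on an irrational line accumulates at $\Or$.
So the pull-back of the volume is a constant multiple of Lebesgue measure.
Moreover, by (\ref{prim}), $\R^n\setminus\Omega$ is contained in the locally finite union of the rays $\{\lambda p\mid\lambda\geq c\}$, where $p$ is primitive and $c>0$ is fixed.

The set $\mathcal R=\{(x,x')\mid\bar h(x)=\bar h(x')\}$ is a closed invariant $n$-dimensional submanifold of $\Omega\times\Omega$.
Near any of its points it is the graph of a volume-preserving map $\varphi$ defined on a ball $W$.
For $p\in\Z^n\setminus\{\Or\}$, almost every orbit of the stabilizer $\Gamma_p$ is dense in $\R^n$.
Indeed, $\Gamma_p$ acts on $\R^n/\R p$ through a lattice of $SL(n-1,\R)$, hence ergodically, and its transvections have dense orbits on almost every line parallel to $p$.
Choose $x\in W$ whose $\Gamma_p$-orbit is dense for all $p$.

Since $\mathcal R$ has no interior points, the first result above shows that $\varphi(x)=\lambda x+\mu p$ for some $p\in\Z^n\setminus\{\Or\}$ and $\lambda,\mu\in\R$.
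The map $A(z)=\lambda z+\mu p$ commutes with $\Gamma_p$, so $\mathcal R$ contains its graph over $\Omega\cap A^{-1}\Omega$.
Thus $\varphi=A$ near $x$, and $\lambda=\pm1$.
As $n\geq3$, the set $W\cap A^{-1}\Omega$ is connected and dense in $W$.
It follows that $\varphi=A$ on $W$.

Therefore $\bar h(\Omega)$ is equivariantly diffeomorphic to $\mathcal A\Omega/\mathcal A$, where $\mathcal A$ is the group of the maps $A(z)=\pm z+w$ with $\bar h\circ A=\bar h$ on $\Omega\cap A^{-1}\Omega$.
Since $\bar h$ is locally injective, $\mathcal A$ acts freely on $\mathcal A\Omega$, and its group of translations $\Lambda$ is discrete.
Since $M$ has finite volume and $\Omega$ does not, $\Lambda$ is non-trivial.
Being $\Gamma$-invariant, it is a lattice.
The complement $F$ of $\mathcal A\Omega/\Lambda$ in $\R^n/\Lambda$ is finite by the second result above, and we take $E=\mathcal A/\Lambda$.
\end{proof}

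\end{document}
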